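\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ia}{\frac1{2\alpha}}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\Large Strict positivity for fractional heat equations\\[2mm] with non-Lipschitz noise}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the zero set of nonnegative solutions to (F) $\partial_tu+(-\Delta)^\alpha u=u^\gamma\dot W$ in $(0,\infty)\times\R$, where $\alpha\in(\frac12,1)$, $\gamma\in(0,1)$ and $\dot W$ is space-time white noise. We prove that the threshold for strict positivity is $\gamma^*:=\frac12+\frac1{4\alpha}$. If $\gamma\ge\gamma^*$, then almost surely, at every time, a solution of (F) is either identically zero or positive everywhere. If $\gamma<\gamma^*$ and the initial datum has compact support, then at each fixed time the solution is positive only on a set of finite measure. For $\frac12\le\gamma<\gamma^*$ we determine $\PP(u(t,x)>0)$ up to constants.

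We also consider the superprocess in $\R^N$ with generator $-(-\Delta)^\alpha$, $\alpha\in(0,1)$, and branching mechanism $r^p$. If $1<p\le p^{**}:=1+\frac{2\alpha}{N+2\alpha}$, it locally dominates a positive multiple of Lebesgue measure at all times before extinction. This settles the case $p=p^{**}$ left open by Hughes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\alpha\in(\frac12,1)$ and let $\dot W$ be a space-time white noise on $Q_\infty=(0,\infty)\times\R$. Our main subject is the zero set of nonnegative solutions to
\begin{equation}\label{spde}
\begin{array}{rl}
\partial_tu+(-\Delta)^\alpha u=\sigma(u)\dot W&\quad\text{in } Q_\infty,\\[1mm]
u(0,\cdot)=u_0&\quad\text{in } \R.
\end{array}
\end{equation}
Here $(-\Delta)^\alpha$ has Fourier symbol $|\xi|^{2\alpha}$ and $u_0\ge0$ is bounded and continuous. The function $\sigma:\R_+\to\R$ is continuous, vanishes at $0$ and grows at most linearly. The model case is $\sigma(r)=r^\gamma$ with $0<\gamma\le1$.

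When the diffusion is the Laplacian, the picture is classical. Mueller \cite{Mu} proved that solutions are strictly positive for $\gamma=1$. For $\gamma<1$ they keep a compact support, by results of Iscoe \cite{Is}, Shiga \cite{Sh}, and Mueller and Perkins \cite{MP}. Han, Kim and Yi \cite{HKY} refined this dichotomy beyond powers.

For $\alpha<1$, Chen and Kim \cite{CK} proved strict positivity when $\sigma$ is Lipschitz. Below the Lipschitz exponent, the available results concern $\gamma=\frac12$, where $u$ is the density of a superprocess. At a fixed time its support is empty or equal to $\R$ \cite{EP}, although $u$ is positive only on a set of finite measure \cite{Hu}. Hong and Mytnik \cite{HM} have recently shown that the support is compact at exceptional times. To our knowledge, it has remained open for which $\gamma<1$, if any, Mueller's theorem holds for (\ref{spde}).

We answer this question with an idea of Chen, V\'eron and Wang \cite{CVW}. They studied the solutions $v_k$ of
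\begin{equation}\label{pde}
\partial_tv+(-\Delta)^\alpha v+v^p=0\quad\text{in }(0,\infty)\times\R^N,\qquad v(0,\cdot)=k\delta_0,
\end{equation}
for $1<p<p^*:=1+\frac{2\alpha}N$, and discovered a second critical exponent
$$p^{**}=1+\frac{2\alpha}{N+2\alpha}.$$
As $k\to\infty$, $v_k$ converges to a very singular solution if $p>p^{**}$, and to a function of $t$ alone if $p<p^{**}$. Chen and V\'eron \cite{CV} showed that $p=p^{**}$ belongs to the second case.

The reason for this transition is that the tail $t|x|^{-N-2\alpha}$ of the heat kernel is linear in $t$, so that mass located anywhere acts everywhere as a source. This source competes with the scale $t^{\kappa_p}$ of the nonlinearity, where $\kappa_p=\frac1{p-1}-\frac N{2\alpha}$, and $\kappa_p=1$ exactly when $p=p^{**}$. If $\kappa_p<1$, a self-similar barrier keeps the tail under control. For (\ref{spde}) the corresponding scale is $t^{\kappa_\gamma}$, where
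\begin{equation}\label{exp}
\gamma^*=\frac12+\frac1{4\alpha},\qquad \kappa_\gamma=\frac{1-\gamma^*}{1-\gamma}.
\end{equation}
This suggests the threshold $\gamma^*$, and we prove that it is the right one.

We denote by $H(t,x)$ the heat kernel of $(-\Delta)^\alpha$ and put $\HH_tf=H(t,\cdot)*f$. The filtration $(\F_t)$ satisfies the usual conditions, and stochastic integrals are those of Walsh \cite{Wa}.

\begin{definition}
A solution of (\ref{spde}) is a nonnegative, continuous, adapted field $u$ such that $\sup_{t\le T,\,x\in\R}\E\,u(t,x)^2<\infty$ for every $T$ and, for each $(t,x)\in Q_\infty$, almost surely
$$u(t,x)=\HH_tu_0(x)+\int_0^t\!\!\int_\R H(t-s,x-y)\sigma(u(s,y))\,W(ds,dy).$$
\end{definition}

Solutions exist on a suitable probability space, by Lipschitz approximation, the comparison principle of \cite{CK} and the tightness argument of \cite{Sh}. Our results apply to every solution, and no uniqueness is used. For $\gamma\in[\frac12,1)$ we introduce the condition
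$$(H_\gamma)\qquad\text{there is $L>0$ such that }\ \sigma(r)^2\le L(r^{2\gamma}+r^2)\ \text{ for all } r\ge0.$$
It becomes stronger as $\gamma$ increases.

\begin{teo}\label{T1}
Let $u$ be a solution of (\ref{spde}).

\noindent$(i)$ Assume $(H_{\gamma^*})$. Then almost surely, for every $t>0$, either $u(t,\cdot)\equiv0$ or $u(t,x)>0$ for all $x\in\R$.

\noindent$(ii)$ Assume $(H_\gamma)$ for some $\gamma>\frac12$. Then almost surely, for every $t>0$, the support of $u(t,\cdot)$ is either empty or $\R$.
\end{teo}

By \cite{HM}, part $(ii)$ fails for $\gamma=\frac12$. The next theorem shows that part $(i)$ fails for every $\gamma<\gamma^*$.

\begin{teo}\label{T2}
Let $u$ be a solution of (\ref{spde}) and let $0<\gamma<\gamma^*$.

\noindent$(i)$ If $\gamma\ge\frac12$ and $\sigma(r)=r^\gamma$, there is $C=C(\alpha,\gamma)$ such that, for all $(t,x)\in Q_\infty$,
$$C^{-1}\min\{1,t^{-\kappa_\gamma}\HH_tu_0(x)\}\le\PP(u(t,x)>0)\le C\min\{1,t^{-\kappa_\gamma}\HH_tu_0(x)\}.$$

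\noindent$(ii)$ If $|\sigma(r)|\ge c\,r^\gamma$ on $[0,1]$ for some $c>0$ and $u_0$ has compact support, then for every $t>0$ the set $\{x:u(t,x)>0\}$ has finite expected Lebesgue measure.
\end{teo}

Since $\E u(t,x)=\HH_tu_0(x)$, the two theorems give a complete answer for $\sigma(r)=r^\gamma$ and compactly supported $u_0\not\equiv0$. For any $t>0$,
$$\PP\big(u(t,x)>0\text{ for all }x\big)>0\quad\Longleftrightarrow\quad\gamma\ge\gamma^*.$$
For $\frac12<\gamma<\gamma^*$, the positivity set at a fixed time before extinction is open, dense and of finite measure. Notice that $\gamma^*$ does not tend to $1$ as $\alpha\to1$. Its limit $\frac34$ is the critical exponent for pathwise uniqueness in the case of the Laplacian \cite{MyP,MMP,LXY}.

Our last result concerns superprocesses, for any $N\ge1$ and $\alpha\in(0,1)$. Let $V_tf$ be the bounded mild solution of the equation in (\ref{pde}) with bounded continuous datum $f\ge0$. For $1<p\le2$, the associated superprocess \cite{Da} is the c\`adl\`ag Markov process $X$, with values in the finite measures on $\R^N$, such that
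\begin{equation}\label{lap}
\E\big[e^{-X_{s+t}(f)}\,\big|\,\F_s\big]=e^{-X_s(V_tf)},\qquad\text{where } X_s(f)=\int f\,dX_s.
\end{equation}
Hughes \cite{Hu} deduced from \cite{CVW} that for $p^{**}<p<p^*$ the density of $X_t$ is positive only on a set of finite measure. For $N=1$ and $p<2\alpha$ the density at a fixed time is continuous. In that case he proved that it is positive everywhere on $\{X_t\ne0\}$ if $p<p^{**}$, and he left the case $p=p^{**}$ open.

\begin{teo}\label{T3}
Let $N\ge1$, $\alpha\in(0,1)$ and $1<p\le p^{**}$, and let $X_0$ be a finite measure. Then almost surely, for every $t>0$ such that $X_t\ne0$ and every ball $B$, there is $c>0$ such that $X_t\ge c\,dx$ on $B$.
\end{teo}

This answers Hughes's question in the affirmative. It also extends his theorem to all dimensions, to discontinuous densities, and to all times simultaneously.

The main difficulty lies in the critical cases $\gamma=\gamma^*$ and $p=p^{**}$. There the source and the nonlinearity are balanced at every scale, and estimates made one scale at a time do not exclude exceptional zeros. The new point is that the mass delivered at one scale is itself a source for all smaller scales. The source therefore becomes arbitrarily strong as one approaches a given point, and small values of the solution have a probability smaller than any power.

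Besides \cite{CVW}, we use some known devices. Barriers for an absorption equation were used to study supports in \cite{Is,MP}, and moment bounds in terms of the heat potential of the datum are in the spirit of \cite{CD}.

Section 2 contains estimates for the heat kernel and for the martingales attached to a solution. Theorem \ref{T1} is proved in Section 3. In Section 4 we construct two barriers and prove Theorem \ref{T2}, and in Section 5 we prove Theorem \ref{T3}. The positive constants $c,C$ may change from line to line.

\section{Linear and moment estimates}

\subsection{The heat kernel}

For $N\ge1$ and $\alpha\in(0,1)$ we have, by \cite{BG,BJ} and scaling,
\begin{equation}\label{ker}
\frac{c\,t}{(t^{\ia}+|x|)^{N+2\alpha}}\le H(t,x)\le\frac{C\,t}{(t^{\ia}+|x|)^{N+2\alpha}},\qquad
t|\partial_tH|+t^{\ia}|\nabla H|\le CH.
\end{equation}
Until the end of Section 3 we take $N=1$ and $\alpha>\frac12$, and we set
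$$a=1-\gamma^*,\qquad\text{so that}\qquad 2a=1-\tfrac1{2\alpha}.$$
Throughout, $\phi$ denotes the uniform probability measure on an interval of length $\ell\ge0$. It is a Dirac mass when $\ell=0$, and then $1/\ell=\infty$.

\begin{lemma}\label{L1}
Let $f\ge0$, $1\le\beta\le2$, $0<q<\tau$ and $\xi=\min\{1,\tau^{\ia}/\ell\}$. Then
$$\int_\R(\HH_{\tau-q}\phi)^2(\HH_qf)^\beta\,dz\le C\min\{q,\tau-q\}^{-\ia}\,\xi^{2-\beta}\Big(\int\HH_\tau f\,d\phi\Big)^\beta.$$
\end{lemma}
{\bf Proof.} Put $D=\min\{q,\tau-q\}^{-\ia}$ and $Y=\int\HH_\tau f\,d\phi$. One of the numbers $(\tau-q)^{\ia}+|x-z|$ and $q^{\ia}+|z-y|$ is at least $c(\tau^{\ia}+|x-y|)$. Hence (\ref{ker}) gives the inequality, well known from \cite{BJ},
$$H(\tau-q,x-z)H(q,z-y)\le CD\,H(\tau,x-y).$$
The function $g=\HH_{\tau-q}\phi\cdot\HH_qf$ has integral $Y$, and this inequality shows that $g\le CDY$. Moreover
$$\HH_{\tau-q}\phi\le\min\{C(\tau-q)^{-\ia},1/\ell\}\le CD\xi.$$
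The result follows, since the integrand equals $(\HH_{\tau-q}\phi)^{2-\beta}g^{\beta-1}g$.\fin

\subsection{The martingales attached to a solution}

We first recall some standard properties of a solution $u$. Write $\sigma(u)=\psi\,(1+u)$ with $\psi$ bounded and predictable. Picard iteration for this linear equation shows that all moments of $u$ are bounded on $[0,T]\times\R$. The Burkholder inequality and Kolmogorov's criterion then give, as in \cite{CD,CK},
\begin{equation}\label{hol}
\sup_{x\in\R}\ \E\,\big\|u-\HH_\cdot u_0\big\|^k_{C^{a/2}([0,T]\times[x-R,x+R])}<\infty\qquad\text{for all }k,T,R>0.
\end{equation}
In particular, almost surely $u$ is locally H\"older continuous of order $a/2$ in $Q_\infty$, and $\sup_{t\le T}u(t,x)=O(|x|^{1/2})$ at infinity. By the stochastic Fubini theorem, for fixed $t$,
\begin{equation}\label{mart}
Y_s:=\int\HH_{t-s}u(s)\,d\phi=Y_0+\int_0^s\!\!\int_\R\HH_{t-q}\phi(y)\,\sigma(u(q,y))\,W(dq,dy),\qquad0\le s\le t.
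\end{equation}
Thus $Y$ is a continuous square integrable martingale with $Y_t=\int u(t)\,d\phi$. We write $\E_s$ for the conditional expectation given $\F_s$.

\begin{lemma}\label{L2}
Let $\delta,\lambda>0$ and assume that $\sigma(r)^2\le L_0\delta^{-2a}(\lambda r+r^2)$ for all $r\ge0$. Fix $s\ge0$ and put $h(\tau,y)=\HH_\tau u(s)(y)$. Then
$$\E_s\,u(s+\tau,y)^2\le C\,h(\tau,y)\big(h(\tau,y)+\lambda\big)\qquad\text{for }0<\tau\le\delta,\ y\in\R,$$
where $C$ depends only on $\alpha$ and $L_0$.
\end{lemma}
{\bf Proof.} Let $F(\tau,y)=\E_su(s+\tau,y)^2$, $G=h^2+\lambda h$, and
$$\mathcal Tf(\tau,y)=L_0\delta^{-2a}\int_0^\tau\!\!\int_\R H(\tau-q,y-z)^2f(q,z)\,dzdq.$$
Since $\E_su(s+q,z)=h(q,z)$, It\^o's isometry gives $F\le h^2+\mathcal T(\lambda h+F)$. Let $G_\mu=e^{\mu\tau/\delta}G$. Lemma \ref{L1}, with $\ell=0$ and $\beta=1,2$, gives
$$\mathcal TG_\mu\le CL_0\,G_\mu\sup_{0<\tau\le1}\int_0^\tau\min\{q,\tau-q\}^{-\ia}e^{-\mu(\tau-q)}dq.$$
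As $2\alpha>1$, H\"older's inequality shows that the supremum tends to $0$ when $\mu\to\infty$. Fix $\mu=\mu(\alpha,L_0)$ such that $\mathcal TG_\mu\le\frac14G_\mu$. Then $h^2+\mathcal T(\lambda h+2G_\mu)\le2G_\mu$, and so
$$(F-2G_\mu)_+\le\mathcal T(F-2G_\mu)_+.$$
The bounded function $e(\tau)=\sup_y\E(F-2G_\mu)_+(\tau,y)$ therefore satisfies $e(\tau)\le C_\delta\int_0^\tau(\tau-q)^{-\ia}e(q)\,dq$. Hence $e=0$.\fin

The lemma will be applied with $\lambda=\delta^{\kappa_\gamma}$. For $\frac12\le\gamma<1$ we then have
\begin{equation}\label{young}
\lambda^{2-2\gamma}=\delta^{2a}\qquad\text{and}\qquad r^{2\gamma}\le\delta^{-2a}(\lambda r+r^2)\quad\text{for all } r\ge0.
\end{equation}

\begin{lemma}\label{L3}
Assume $(H_\gamma)$ with $\frac12\le\gamma<1$. Let $Y$ be given by (\ref{mart}), let $T\le t$ be a stopping time and put $\delta=t-T$. Then, on $\{0<\delta\le1,\ Y_T>0\}$,
$$\E_T(Y_t-Y_T)^2\le CY_T^2\big(\Xi+\Xi^{2-2\gamma}+\delta^{2a}\big),\qquad\text{where }\ \Xi=\frac{\delta^{\kappa_\gamma}\min\{1,\delta^{\ia}/\ell\}}{Y_T}.$$
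\end{lemma}
{\bf Proof.} Suppose first that $T=s$ is deterministic. Put $\lambda=\delta^{\kappa_\gamma}\le1$, $\xi=\min\{1,\delta^{\ia}/\ell\}$ and $h=\HH_qu(s)(z)$, where $0<q<\delta$. By (\ref{young}) and Lemma \ref{L2}, $\E_su(s+q,z)^2\le Ch(h+\lambda)$. Interpolation with the first moment gives $\E_su(s+q,z)^{2\gamma}\le Ch(h+\lambda)^{2\gamma-1}$. Therefore
$$\E_s\,\sigma(u(s+q,z))^2\le C(\lambda^{2\gamma-1}h+h^{2\gamma}+h^2).$$
We multiply by $(\HH_{\delta-q}\phi)^2$ and integrate, using Lemma \ref{L1} with $\beta=1,2\gamma,2$. Since
$$\int_0^\delta\min\{q,\delta-q\}^{-\ia}dq=C\delta^{2a}=C\lambda^{2-2\gamma},$$
we obtain
$$\E_s(Y_t-Y_s)^2\le C\big(\lambda\xi Y_s+(\lambda\xi)^{2-2\gamma}Y_s^{2\gamma}+\delta^{2a}Y_s^2\big).$$
The right-hand side is continuous in $s$, and $\sup_sY_s\in L^2$. The inequality thus extends to $T$, on approximating $T$ from above by stopping times with finitely many values.\fin

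The next lemma is the usual John--Nirenberg iteration.

\begin{lemma}\label{L4}
Let $Y$ be a continuous square integrable martingale on $[0,t]$, let $S,S'\le t$ be stopping times and let $\theta>0$. Assume that for every stopping time $T$ with $S\le T\le t$,
$$Y_T>0\quad\text{and}\quad\E_T(Y_t-Y_T)^2\le\theta^2Y_T^2\qquad\text{on }\{T<S'\}.$$
Then
$$\PP\big(Y_s\le Y_S/2\text{ for some }s\in[S,S')\,\big|\,\F_S\big)\le4e^{-1/(4\theta)}.$$
\end{lemma}
{\bf Proof.} Let $n=\lfloor1/(4\theta)\rfloor$ and $T_i=\inf\{s\ge S:Y_s\le(1-2i\theta)Y_S\}\wedge t$ for $0\le i\le n$. On $\{T_i<S'\}$ we have $Y_{T_i}=(1-2i\theta)Y_S$. Doob's inequality then gives, for $i<n$,
$$\PP(T_{i+1}<S'\,|\,\F_{T_i})\le\frac{\theta^2Y_{T_i}^2}{(2\theta Y_S)^2}\le\frac14.$$
The event in the statement implies $T_n<S'$, so its conditional probability is at most $4^{-n}$.\fin

\section{Proof of Theorem \ref{T1}}

Fix a rational $t_0\ge0$ and an integer $J\ge1$, and define
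$$\zeta=\inf\Big\{s\ge t_0:\int_{-J}^Ju(s,y)\,dy\le\frac1J\Big\},\qquad\mathcal K=[t_0+J^{-1},J]\times[-J,J].$$
If $t>0$, $u(t,\cdot)\not\equiv0$ and $x\in\R$, then by continuity $(t,x)\in\mathcal K$ and $t<\zeta$ for a suitable $t_0$ and all large $J$. It is therefore enough to work with one pair $(t_0,J)$. In this section the constants may depend on this pair, but not on $(t,x)\in\mathcal K$.

The tail of the kernel enters through the following consequence of (\ref{ker}). There is $b>0$ such that, whenever $\phi$ is supported in $[-J-2,J+2]$ and $t\le J$, the martingale (\ref{mart}) satisfies
\begin{equation}\label{source}
Y_s\ge b\,(t-s)\qquad\text{for }t_0\le s<\zeta\wedge t.
\end{equation}

\begin{proposition}\label{P1}
Assume $(H_{\gamma^*})$. Put $\vartheta=\frac a{2\alpha}$ and $\epsilon_n=2^{-n-1}n^{-2(n+1)/\vartheta}$. For all large $n$ and all $(t,x)\in\mathcal K$,
$$\PP\big(u(t,x)\le\epsilon_n,\ t<\zeta\big)\le\exp(-c\,n^{1+\vartheta/2}).$$
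\end{proposition}
{\bf Proof.} Recall that $\kappa_{\gamma^*}=1$ and $2-2\gamma^*=2a<1$. For $1\le j\le n+1$ set
$$\rho_j=n^{-2j/\vartheta},\qquad s_j=t-\rho_j,\qquad\ell_j=\rho_j^{\ia},\qquad I_j=[x+\ell_j,x+2\ell_j].$$
We take $n$ so large that $s_1\ge t_0$, the intervals $I_j$ are disjoint, and $2n^{-1/2}<b$. Let $\phi_j$ be the uniform probability density on $I_j$. Denote by $Y^j$ and $M$ the martingales (\ref{mart}) associated with $\phi_j$ and $\delta_x$. In particular $M_t=u(t,x)$.\smallskip

\noindent{\it Step 1. Most of the intervals $I_j$ retain some mass.} We say that $Y^j$ is halved after $S$ if $Y^j_s\le Y^j_S/2$ for some $s\in[S,\zeta\wedge t)$. Let $0<\epsilon\le1$, and let $S\in[t_0,t]$ be a stopping time such that $t-S\le\epsilon\rho_j$ on $\{S<\zeta\wedge t\}$. For $S\le T<\zeta\wedge t$, (\ref{source}) shows that the quantities in Lemma \ref{L3} satisfy $\Xi\le\epsilon^{\ia}/b$ and $\delta\le\epsilon$. Hence Lemma \ref{L4} applies with $\theta=C\epsilon^\vartheta$, and
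\begin{equation}\label{half}
\PP(Y^j\text{ is halved after }S\,|\,\F_S)\le4\exp(-c\,\epsilon^{-\vartheta}).
\end{equation}

For $1\le j\le n$ consider the events
$$A_j=\{s_{j+1}<\zeta,\ Y^j_{s_{j+1}}\le n^{-1/2}\rho_j\}\in\F_{s_{j+1}},\qquad A_j'=\{Y^j\text{ is halved after }s_{j+1}\}.$$
By (\ref{half}) with $\epsilon=n^{-2/\vartheta}$, we have $\PP(A_j')\le4e^{-cn^2}$. To estimate $A_j$, let
$$S=\inf\{s\ge s_j:Y^j_s\le2n^{-1/2}\rho_j\}\wedge t.$$
By (\ref{source}), $t-S\le2b^{-1}n^{-1/2}\rho_j$ on $\{S<\zeta\wedge t\}$. On $A_j$ we have $Y^j_{s_j}\ge b\rho_j>2n^{-1/2}\rho_j$. Thus $Y^j_S=2n^{-1/2}\rho_j$, and $Y^j$ is halved after $S$. Now (\ref{half}) gives
$$\PP(A_j\,|\,\F_{s_j})\le4\exp(-c\,n^{\vartheta/2}).$$
Let $\mathcal B$ be the event that some $A_j'$ occurs or that at least $n/2$ of the $A_j$ occur. By successive conditioning, for large $n$,
\begin{equation}\label{bad}
\PP(\mathcal B)\le4ne^{-cn^2}+2^n\big(4e^{-cn^{\vartheta/2}}\big)^{n/2}\le\exp(-c\,n^{1+\vartheta/2}).
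\end{equation}

\noindent{\it Step 2. This mass strengthens the source at $x$.} On $\{t<\zeta\}\setminus\mathcal B$ we have
$$\sum_{j=1}^n\frac{Y^j_s}{\rho_j}\ge\frac n2\cdot\frac{n^{-1/2}}2=\frac{\sqrt n}4\qquad\text{for }s_{n+1}\le s<t.$$
Put $\delta=t-s\le\rho_{n+1}$. The intervals $I_j$ being disjoint, (\ref{ker}) gives $H(\delta,x-\cdot)\ge c\,\delta\sum_{j\le n}\phi_j/\rho_j$. We apply $\HH_\delta$, use $H(2\delta,\cdot)\le CH(\delta,\cdot)$, and integrate against $u(s)$. We obtain $c_*>0$, independent of $n$, such that on $\{t<\zeta\}\setminus\mathcal B$,
\begin{equation}\label{strong}
M_s\ge c_*\sqrt n\,(t-s)\qquad\text{for }s_{n+1}\le s<t.
\end{equation}

\noindent{\it Step 3. A strong source dominates the noise.} Let
$$S'=\inf\{s\ge s_{n+1}:M_s<c_*\sqrt n\,(t-s)\}\wedge t.$$
For $s_{n+1}\le T<S'$, the quantities in Lemma \ref{L3} for $M$ satisfy $\Xi\le(c_*\sqrt n)^{-1}$ and $\delta\le1/n$. Define
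$$S_0=s_{n+1},\qquad S_{i+1}=\inf\{s\ge S_i:M_s\le M_{S_i}/2\}\wedge t.$$
Applying Lemma \ref{L4} $n$ times, with $\theta=Cn^{-a/2}$, we get
\begin{equation}\label{last}
\PP(S_n<S')\le\big(4e^{-cn^{a/2}}\big)^n.
\end{equation}
On $\{t<\zeta\}\setminus\mathcal B$, (\ref{strong}) shows that $S'=t$, and that $M_{S_0}\ge\rho_{n+1}$ for large $n$. If moreover $M_t\le\epsilon_n=2^{-n-1}\rho_{n+1}$, then $S_n<t$ by continuity. Since $a\ge\vartheta$, the proposition follows from (\ref{bad}) and (\ref{last}).\fin

\noindent{\bf Proof of Theorem \ref{T1} $(i)$.} Choose a grid in $\mathcal K$ such that each $(t,x)\in\mathcal K$ is within distance $\epsilon_n^{4/a}$ of a grid point $(t',x')$ with $t'\le t$. As $\log(1/\epsilon_n)\le Cn\log n$, we need at most $e^{Cn\log n}$ points. By Proposition \ref{P1} and the Borel--Cantelli lemma, almost surely for large $n$ we have $u(t',x')>\epsilon_n$ at all grid points with $t'<\zeta$. By (\ref{hol}) there is a finite random constant $\Lambda$ such that, for large $n$,
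$$u(t,x)\ge\epsilon_n-\Lambda\epsilon_n^2>0\qquad\text{for all }(t,x)\in\mathcal K\text{ with }t<\zeta.$$
This proves the statement.\fin

\noindent{\bf Proof of Theorem \ref{T1} $(ii)$.} Let $\phi$ correspond to a fixed nondegenerate rational interval in $[-J,J]$. Let $t\in[t_0+J^{-1},J]$ and $0<\epsilon\le1/J$. For $t-\epsilon\le T<\zeta\wedge t$, (\ref{source}) gives $\Xi\le C\epsilon^{\kappa_\gamma-2a}$, and $\kappa_\gamma>2a$ because $\gamma>\frac12$. By Lemmas \ref{L3} and \ref{L4}, with $S=t-\epsilon$, there is $\nu>0$ such that
$$\PP\Big(\int u(t)\,d\phi<\frac{b\epsilon}2,\ t<\zeta\Big)\le4\exp(-c\,\epsilon^{-\nu}).$$
The same grid argument, with $\epsilon=2^{-n}$, shows that almost surely $\int u(t)\,d\phi>0$ for all such $t<\zeta$. There are only countably many rational intervals, so the proof is complete.\fin

\section{Self-similar barriers}

Let $N\ge1$ and $\alpha\in(0,1)$. Following the method of \cite[Section 5]{CVW}, we construct barriers whose profile has the tail of the heat kernel. Put $\langle y\rangle=(1+|y|^2)^{1/2}$ and
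$$m_0=1+\frac N{2\alpha},\qquad w(y)=\big(1+\langle y\rangle^{2\alpha}\big)^{-m_0},\qquad
\chi(y)=-\frac{y\cdot\nabla w}{2\alpha w}=m_0\frac{|y|^2\langle y\rangle^{2\alpha-2}}{1+\langle y\rangle^{2\alpha}}.$$
Then $w$ is comparable to $\langle y\rangle^{-N-2\alpha}$, and
\begin{equation}\label{chi}
0\le\chi\le m_0(1-w^{1/m_0}),\qquad\lim_{|y|\to\infty}\chi(y)=m_0.
\end{equation}

\begin{lemma}\label{L5}
There are $C_1,c_1,R_0>0$ such that $|(-\Delta)^\alpha w|\le C_1w$ in $\R^N$ and $(-\Delta)^\alpha w\le-c_1w$ for $|y|\ge R_0$.
\end{lemma}
{\bf Proof.} Up to a positive constant, $(-\Delta)^\alpha w(y)$ is the principal value of $\int(w(y)-w(z))|y-z|^{-N-2\alpha}dz$. Let $|y|$ be large. Since $|D^2w|\le C\langle\cdot\rangle^{-2}w$, the region $|z-y|\le|y|/2$ contributes $O(|y|^{-2\alpha}w(y))$. So does the term $w(y)$ in the complementary region. By dominated convergence, the remaining part equals $-(\|w\|_{L^1}+o(1))|y|^{-N-2\alpha}$. As $(-\Delta)^\alpha w$ is locally bounded, both claims follow.\fin

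For $m>0$ and a smooth positive function $R(t)$, let
$$\Psi(t,x)=t^{-m}w(y),\qquad y=(tR(t))^{-\ia}x.$$
Differentiation gives
\begin{equation}\label{id}
\frac t\Psi\big(\partial_t\Psi+(-\Delta)^\alpha\Psi\big)=-m+\chi(y)\Big(1+\frac{tR'}R\Big)+\frac1R\,\frac{(-\Delta)^\alpha w(y)}{w(y)}.
\end{equation}

\subsection{The case $\gamma<\gamma^*$}

Here $N=1$ and $\alpha>\frac12$.

\begin{proposition}\label{P2}
Let $\frac12\le\gamma<\gamma^*$ and $K\in\{1,\infty\}$. Assume that $\sigma(r)^2\ge l\,r^{2\gamma}$ whenever $0\le r\le K$, where $l>0$. There are $C$ and $R_*$, depending only on $\alpha,\gamma,l$, such that
$$\PP(u(t,x)>0)\le Ct^{-\kappa_\gamma}\HH_tu_0(x)+\PP\Big(\sup_{D_x}u>K\Big),$$
where $D_x=[0,t]\times\{y:|y-x|\le R_*t^{\ia}\}$.
\end{proposition}
{\bf Proof.} {\it Step 1. The test function.} Since $\kappa_\gamma<1$, we can fix $m$ with $\kappa_\gamma+\ia<m<m_0$. Take for $R$ the constant $2C_1/(m_0-m)$. By (\ref{chi}) and Lemma \ref{L5}, the right-hand side of (\ref{id}) is bounded below, and it is nonnegative for large $|y|$. Hence there is $R_*$ such that
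\begin{equation}\label{super}
\big(\partial_\tau+(-\Delta)^\alpha\big)\Psi(\tau,y)\ge-\frac C\tau\,\Psi(\tau,y)\,{\bf 1}_{\{|y|\le R_*\tau^{1/(2\alpha)}\}}.
\end{equation}
For $0\le s<t$ put $\tau=t-s$ and $I_\tau=\{y:|y-x|\le R_*\tau^{\ia}\}$. With $A=t^{m-\ia-\kappa_\gamma}$, define
$$Z_s=A\int_\R u(s,y)\Psi(\tau,x-y)\,dy,\qquad z_s=A\int_{I_\tau}u(s,y)\Psi(\tau,x-y)\,dy.$$
By (\ref{ker}), $Z_0\le Ct^{-\kappa_\gamma}\HH_tu_0(x)$, and we may assume that $Z_0<1$. Since $m>\ia$, the continuity of $u$ shows that
\begin{equation}\label{blow}
Z_s\to\infty\ \text{ as }s\uparrow t\qquad\text{on }\{u(t,x)>0\}.
\end{equation}

By the weak form of (\ref{spde}) and (\ref{super}), $Z$ is a continuous semimartingale on $[0,t)$ whose drift is at most $Cz_s/\tau$. On $I_\tau$ the function $\Psi(\tau,x-\cdot)$ is comparable to $\tau^{-m}$. As long as $u(s)\le K$ on $I_\tau$, Jensen's inequality therefore gives
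$$\frac{d\langle Z\rangle_s}{ds}\ge cA^2\tau^{-2m}\int_{I_\tau}u^{2\gamma}dy
\ge cA^{2-2\gamma}\tau^{-2m(1-\gamma)-\frac{2\gamma-1}{2\alpha}}z_s^{2\gamma}
=\frac c\tau\Big(\frac t\tau\Big)^\epsilon z_s^{2\gamma},$$
where $\epsilon=2(1-\gamma)(m-\ia-\kappa_\gamma)>0$.\smallskip

\noindent{\it Step 2. The noise absorbs the drift.} Let $\Phi(r)=r-\frac14r^{3-2\gamma}$. On $(0,1]$ we have
$$\tfrac34r\le\Phi(r)\le r,\qquad\tfrac12\le\Phi'(r)\le1,\qquad\Phi''(r)=-c\,r^{1-2\gamma}.$$
Fix $0<\eta<1-Z_0$ and put $\bar Z=Z+\eta$. Let $S$ be the infimum of the times $s<t$ at which $\bar Z_s\ge1$ or $\sup_{I_t}u(s,\cdot)>K$, with $S=t$ if there is no such time. Write $\varsigma=z_s/\bar Z_s\in[0,1]$, so that $\varsigma^{2\gamma}\ge\varsigma^2$. By It\^o's formula, before time $S$ the drift of $\Phi(\bar Z)$ is at most
$$\frac{\bar Z_s}\tau\Big(C\varsigma-c\Big(\frac t\tau\Big)^\epsilon\varsigma^2\Big)\le\frac C\tau\Big(\frac\tau t\Big)^\epsilon\Phi(\bar Z_s).$$
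Since $\int_0^t\tau^{-1}(\tau/t)^\epsilon d\tau=1/\epsilon$, Gronwall's lemma gives $\E\,\Phi(\bar Z_{s\wedge S})\le C(Z_0+\eta)$ for all $s<t$. Hence
$$\PP(S<t,\ \bar Z_S=1)\le C(Z_0+\eta).$$
By (\ref{blow}), this event contains $\{u(t,x)>0,\ \sup_{D_x}u\le K\}$. We conclude by letting $\eta\to0$.\fin

\noindent{\bf Proof of Theorem \ref{T2} $(i)$.} The upper bound is Proposition \ref{P2} with $K=\infty$. For the lower bound, put $h=\HH_tu_0(x)$, which we may assume to be positive. By (\ref{young}), Lemma \ref{L2} applies with $s=0$, $\delta=t$, $\lambda=t^{\kappa_\gamma}$ and $L_0=1$. The Cauchy--Schwarz inequality gives
$$\PP(u(t,x)>0)\ge\frac{(\E u(t,x))^2}{\E\,u(t,x)^2}\ge\frac{c\,h}{h+t^{\kappa_\gamma}},$$
which is the required estimate.\fin

\noindent{\bf Proof of Theorem \ref{T2} $(ii)$.} Increasing $\gamma$ if necessary, we may assume that $\gamma\ge\frac12$. By Proposition \ref{P2} with $K=1$, it suffices to show that $x\mapsto\PP(\sup_{D_x}u>1)$ is integrable at infinity.

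Let $|x|$ be large and put $U=u-\HH_\cdot u_0$. On $D_x$ we have $\HH_\cdot u_0\le C|x|^{-1-2\alpha}\le\frac12$, and so $\E|U|\le C|x|^{-1-2\alpha}$. By (\ref{hol}), the $C^{a/2}(D_x)$ norm of $U$ exceeds $|x|^{a/8}$ with probability at most $C|x|^{-2}$. Outside this event, $\sup_{D_x}u>1$ implies that $U>\frac14$ at some point of a fixed grid of mesh $c|x|^{-1/4}$. This grid has at most $C|x|^{1/2}$ points. Therefore
$$\PP\Big(\sup_{D_x}u>1\Big)\le C|x|^{-2}+C|x|^{-\frac12-2\alpha},$$
which is integrable at infinity.\fin

\subsection{The case $1<p\le p^{**}$}

We return to $N\ge1$ and $\alpha\in(0,1)$. Note that now $\kappa_p\ge1$. We recall the following facts from \cite{CVW}, and from \cite{CV,Hu} for $N=1$. Problem (\ref{pde}) has a unique nonnegative solution $v_k$. It increases with $k$, converges weakly to $k\delta_0$ as $t\to0$, and satisfies
\begin{equation}\label{vk}
v_k\le kH,\qquad v_k(t+\tau,\cdot)=V_t\big(v_k(\tau,\cdot)\big).
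\end{equation}
In particular $v_k^{p-1}\le Ck^{p-1}t^{-1+\kappa_p(p-1)}$. Comparison with the linear equation having this potential yields
\begin{equation}\label{lin}
v_k(t,x)\ge kH(t,x)\exp\big(-C(kt^{\kappa_p})^{p-1}\big).
\end{equation}

\begin{proposition}\label{P3}
Assume $1<p\le p^{**}$ and let $\tau_k=k^{-1/(2\kappa_p)}$. For all large $k$,
$$v_k(\tau_k,x)\ge c\,(\log k)^{m_0}\langle x\rangle^{-N-2\alpha}\qquad\text{for all }x\in\R^N.$$
\end{proposition}
{\bf Proof.} If $p<p^{**}$, then $\kappa_p>1$. By (\ref{lin}) and (\ref{ker}),
$$v_k(\tau_k,x)\ge v_{\sqrt k}(\tau_k,x)\ge c\,\tau_k^{1-\kappa_p}\langle x\rangle^{-N-2\alpha},$$
and $\tau_k^{1-\kappa_p}$ is a positive power of $k$. This case is essentially contained in \cite{CVW}.

Now let $p=p^{**}$, so that $p-1=1/m_0$. In (\ref{id}) take
$$m=m_0,\qquad R(t)=R_1+\frac{c_1}{m_0}\log t,\qquad t\ge1.$$
Let $\underline v=\epsilon\Psi$ with $0<\epsilon\le1$. Then $t\,\underline v^{p-1}\le w^{1/m_0}$, and (\ref{chi}) gives
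$$\frac t{\underline v}\big(\partial_t\underline v+(-\Delta)^\alpha\underline v+\underline v^p\big)\le-(m_0-1)w^{1/m_0}+\frac1R\Big(c_1+\frac{(-\Delta)^\alpha w}w\Big).$$
By Lemma \ref{L5}, the right-hand side is nonpositive for $|y|\ge R_0$. It is also nonpositive for $|y|\le R_0$ if $R_1$ is large, independently of $\epsilon$. With $R_1$ fixed in this way, (\ref{lin}) allows us to choose $\epsilon$ so that $\underline v(1,\cdot)\le v_1(1,\cdot)$. The comparison principle for bounded solutions gives $\underline v\le v_1$ for $t\ge1$.

By uniqueness, $v_k(t,x)=k^{m_0}v_1(kt,k^{\ia}x)$. Consequently, for $kt\ge1$,
$$v_k(t,x)\ge\epsilon\,t^{-m_0}w\big((tR(kt))^{-\ia}x\big)\ge c\min\big\{t^{-m_0},\ R(kt)^{m_0}|x|^{-N-2\alpha}\big\}.$$
The choice $t=\tau_k=k^{-1/2}$ completes the proof.\fin

\section{Proof of Theorem \ref{T3}}

For $0\le s<t$ put $M(s;t,x)=X_s(H(t-s,x-\cdot))$. The semigroup $V_t$ preserves order, so (\ref{lap}) and (\ref{vk}) give
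\begin{equation}\label{dual}
\E_s\,e^{-kM(s';t,x)}\le\exp\big(-X_s(v_k(t-s,x-\cdot))\big)\qquad\text{for }0\le s\le s'<t.
\end{equation}
Fix an integer $J\ge2$ and set
$$\omega=\langle\cdot\rangle^{-N-2\alpha},\qquad\zeta=\inf\{s\ge0:X_s(\omega)<1/J\},\qquad\mathcal K=[J^{-1},J]\times B_J.$$
For large $j$ define
$$\delta_j=2^{-j},\qquad s_j(t)=\delta_j\big(\lfloor t/\delta_j\rfloor-1\big),\qquad M_j(t,x)=M(s_j(t);t,x).$$
Then $\delta_j\le t-s_j(t)<2\delta_j$ and $s_j(t)<s_{j+1}(t)$.\smallskip

\noindent{\it Step 1. Estimates at one point.} Let $(t,x)\in[\frac1{2J},J]\times B_{J+1}$. We apply (\ref{dual}) with $k=\delta_j^{-1/8}$, $s'=s_j(t)$ and $s=t-\tau_k$. For large $j$ we have $0\le s\le s'$. The event $\{t<\zeta\}$ is contained in $\{X_s(\omega)\ge1/J\}\in\F_s$. Hence Proposition \ref{P3} and Markov's inequality give
\begin{equation}\label{e1}
\PP\big(M_j(t,x)\le\delta_j^{1/8},\ t<\zeta\big)\le e\cdot\exp(-c\,j^{m_0}).
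\end{equation}
Next we apply (\ref{dual}) with $k=\delta_j^{-1/2}$, $s=s_j(t)$ and $s'=s_{j+1}(t)$. Since $\kappa_p\ge1$, (\ref{lin}) gives $v_k(t-s,\cdot)\ge(1-C\delta_j^{(p-1)/2})kH(t-s,\cdot)$. Therefore
\begin{equation}\label{e2}
\PP\Big(M_{j+1}(t,x)\le\big(1-C\delta_j^{(p-1)/2}\big)M_j(t,x)-\delta_j^{1/4}\Big)\le\exp(-\delta_j^{-1/4}).
\end{equation}

\noindent{\it Step 2. Estimates at all points.} Fix an integer $d\ge1+\ia$ and consider the grid $\delta_j^d\,\mathbb Z^{1+N}$. It has at most $e^{Cj}$ points in $[\frac1{2J},J]\times B_{J+1}$. Since $m_0>1$, the Borel--Cantelli lemma applies to (\ref{e1}) and (\ref{e2}) at these points. Put $\nu=\min\{\frac{p-1}2,\frac18\}$. Almost surely, for large $j$, at each of these grid points with $t<\zeta$ we have
$$M_j>\delta_j^{1/8},\qquad M_{j+1}\ge(1-C\delta_j^\nu)M_j.$$

Given $(t,x)\in\mathcal K$, choose a grid point $(t',x')$ with $t'\le t<t'+\delta_j^d$ and $|x-x'|\le C\delta_j^d$. For $i=j$ and $i=j+1$ we have $s_i(t')=s_i(t)$. The derivative bounds in (\ref{ker}) then give $M_i(t,x)=(1+O(\delta_j))M_i(t',x')$. Hence there is a finite random index $j_0$ such that, for $j\ge j_0$ and all $(t,x)\in\mathcal K$ with $t<\zeta$,
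$$M_j(t,x)\ge\tfrac12\delta_j^{1/8},\qquad M_{j+1}(t,x)\ge(1-C\delta_j^\nu)M_j(t,x).$$
Increasing $j_0$, we may assume that $\prod_{j\ge j_0}(1-C\delta_j^\nu)\ge\frac12$, with all factors positive. Thus $M_j(t,x)\ge c_0:=\frac14\delta_{j_0}^{1/8}$ for all these $j$ and $(t,x)$.\smallskip

\noindent{\it Step 3. Passage to the limit.} For a nonnegative $\varphi\in C_c(B_J)$,
$$\int M_j(t,x)\varphi(x)\,dx=X_{s_j(t)}\big(\HH_{t-s_j(t)}\varphi\big)\longrightarrow X_{t-}(\varphi)\qquad\text{as }j\to\infty.$$
Hence $X_{t-}\ge c_0\,dx$ on $B_J$ for all $t\in[J^{-1},J]$ with $t<\zeta$. By right continuity, $X_t\ge c_0\,dx$ on $B_J$ for $J^{-1}\le t<J\wedge\zeta$.

Finally, the total mass of $X$ is a nonnegative c\`adl\`ag martingale, so it stays at zero as soon as it or its left limit vanishes. If $X_t\ne0$, it follows that $X_s(\omega)$ and its left limits are positive on $[0,t']$ for some $t'>t$. They are then bounded away from zero on this interval, and so $t<\zeta$ for all large $J$. Letting $J\to\infty$ through the integers ends the proof.\fin

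\noindent{\bf Open problem.} Consider $\partial_tu+(-\Delta)^\alpha u=u^\gamma\dot L$ in $(0,\infty)\times\R^N$, where $\dot L$ is a spectrally positive $p$-stable noise and $p<p^*$. We conjecture that nonnegative solutions are locally bounded away from zero before extinction exactly when
$$\gamma\ge\frac{p-1}p\Big(1+\frac N{2\alpha}\Big).$$
For $p=2$ and $N=1$ this condition reads $\gamma\ge\gamma^*$, and for $\gamma=1/p$ it reads $p\le p^{**}$. These are the two cases treated above.

\end{document}
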